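# Affine-Invariant Covariance Estimation: the $1/d$ Barrier Is Computational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $d^{o(1)}$, how robust an affine-invariant covariance estimator in $\mathbb R^d$ can be if it must run in polynomial time. Classical M-estimators have breakdown point of order $1/d$. The minimum covariance determinant estimator reaches nearly $1/2$, at exponential cost. Assuming the randomized Exponential Time Hypothesis, we prove that no polynomial-time estimator tolerates a fraction $d^{-1+\gamma}$ of outliers, for any $\gamma>0$. This holds with any polynomial number of observations, and even if the estimate may be wrong by an exponential factor. The same limit applies to equivariant regression estimators. For heavy-tailed data without outliers, under a weak small-ball condition, polynomial-time estimators need $d^{1-o(1)}\log(1/\delta)$ observations at high confidence $1-\delta$, although $O(d+\log(1/\delta))$ suffice statistically. The proofs use lossless expanders to hide a $d^{o(1)}$-sparse vector in a subspace whose other directions have $d^{1-o(1)}$ large coordinates.

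## 1 Introduction

Let $X\in\mathbb R^d$ have mean zero and an invertible covariance matrix $\mathbf S$. We say that an estimate $\widehat{\mathbf S}$ has *distortion* $K$ if
$$K^{-1}\mathbf S\preccurlyeq\widehat{\mathbf S}\preccurlyeq K\mathbf S. \tag{1}$$
This guarantee does not depend on the coordinate system, and it is the one needed for whitening and for random-design regression.

Ostrovskii and Rudi [OR19] gave a fast estimator with constant distortion for distributions of bounded kurtosis. Up to logarithms, it uses $d\log(1/\delta)$ observations at confidence $1-\delta$. They asked what happens under weaker assumptions, and noted that such bounds were not known for the classical affine equivariant robust estimators.

A factor $d$ is also familiar from the history of those estimators. Maronna [Mar76] found that affine equivariant M-estimators break down once about a $1/d$ fraction of the sample is corrupted. Estimators that withstand nearly one half followed in the 1980s [RL87], but all known algorithms for them are exponential in $d$. This raises a long-standing question: *can one estimator be affine invariant, highly robust, and efficiently computable?*

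We show that it cannot, and that $1/d$ is essentially the limit. For the statistical statements we use a small-ball condition in the spirit of [Men15]:
$$\mathbb P\big\{|\langle X,u\rangle|\ge\beta\,\mathbb E^{1/2}\langle X,u\rangle^2\big\}\ge 1/2\qquad\text{for all }u\in\mathbb R^d. \tag{SB}$$
It is affine invariant and requires only two moments. Bounded kurtosis implies it with $\beta=1/2$, if the probability $1/2$ is replaced by a smaller constant.

**Theorem 1.1** (Simplified version of Theorems 5.1, 5.2, 6.1 and 6.2). *Assume the randomized Exponential Time Hypothesis, and fix $\gamma>0$. No polynomial-time estimator does any of the following.*

1. *Achieve distortion $2^{\mathrm{poly}(d)}$ under* (SB) *with $\beta=d^{-1/2-\gamma}$, from $\mathrm{poly}(d)$ observations of which a fraction $d^{-1+\gamma}$ are outliers.*
2. *Achieve distortion $\mathrm{poly}(d)$ with probability $1-\delta$ under the same condition, from $\mathrm{poly}(d)+d^{1-\gamma}\log(1/\delta)$ observations without outliers.*
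3. *Estimate scatter equivariantly, with at most exponential bias, under a fraction $d^{-1+\gamma}$ of outliers in data in general position.*
4. *Estimate regression coefficients equivariantly, with breakdown point above $d^{-1+\gamma}$ on designs in general position.*

The exponents are sharp. The table collects the resulting picture; the positive results in it are elementary and are included below.

| | Unlimited time | Polynomial time |
|---|---|---|
| Tolerable contamination in 1 | constant | $d^{-1+o(1)}$ |
| Coefficient of $\log(1/\delta)$ in 2 | constant | $d^{1-o(1)}$ |
| Breakdown point in 3 and 4 | nearly $1/2$ | $d^{-1+o(1)}$ |

The exponent $1/2$ in $\beta$ is sharp too. For $\beta\gg d^{-1/2}$, linear programming tolerates many more than $n/d$ outliers (Proposition 5.1). In particular, we do not claim that the estimator of [OR19] is optimal at constant kurtosis. The product $d\log(1/\delta)$ becomes unavoidable when that assumption is sufficiently weakened.

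**Paper Organization.** Section 2 reviews earlier work and states the complexity assumption. Section 3 constructs a subspace, and Section 4 analyzes it. Section 5 derives the lower bounds for covariance estimation. Section 6 treats the classical breakdown point.

**Notation and Conventions.** We write $\|\cdot\|$ for the Euclidean or spectral norm, $e_i$ for the standard basis vectors, $\mathbf 1$ for the all-ones vector, and $x_E$ for the restriction of $x$ to a set $E$ of coordinates. For a vector-valued function $f$ on a finite set, $\|f\|_{1,2}=\sum_p\|f(p)\|$. Since the data are centered, equivariance refers to invertible linear maps; requiring translations as well would only restrict the estimators further. Algorithms may be randomized. They receive rational inputs, and their running time is measured against the input's bit length. In the lower bounds, size parameters are assumed sufficiently large.

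## 2 Background and Related Work

### 2.1 Heavy-Tailed and Robust Covariance Estimation

At constant kurtosis, estimators not known to be efficient attain the rate $\sqrt{(d+\log(1/\delta))/n}$ [AZ26, OlR24], sharpening [MZ20]. Cherapanamjeri et al. [CHK+20] obtained intermediate rates in polynomial time under certifiable moment bounds. They also gave evidence of a barrier for median-of-means methods. Hopkins and Tiegel [HT26] improved the efficient robust guarantees under plain moment bounds.

Lower bounds include statistical query bounds for subquadratic sample sizes [DKS17] and reductions from small-set expansion [HL19]. The bounds here cover every polynomial-time estimator and every polynomial sample size.

### 2.2 Affine Equivariance and the Breakdown Point

The minimum covariance determinant (MCD), minimum volume ellipsoid, and least trimmed squares estimators have breakdown point close to $1/2$ on data in general position [RL87]. Bernholt [Ber06] proved that several such estimators are NP-hard to compute. This does not exclude other estimators with the same robustness. Practical methods either start from small random subsets [RV99], which loses the guarantee [HO02], or give up equivariance [MaZ02].

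The closest work is that of Hardt and Moitra [HM13]. They efficiently recover an $r$-dimensional subspace of $\mathbb R^d$ containing more than an $r/d$ fraction of the points, and show that improving this threshold in general is small-set-expansion hard. For a hyperplane, their algorithm tolerates a $1/d$ fraction of outliers. Their hardness result does not determine how this fraction must decay with $d$.

### 2.3 Sparse Vectors in Subspaces

A hyperplane containing most of the data corresponds to a sparse vector in the column space of the data matrix. Solving real linear equations with a small constant fraction of errors is NP-hard [GR09]. Hardness within factors $2^{\log^{1-\gamma}d}$ is known, under quasi-polynomial reductions, for minimizing the number of violated equations [ABSS97] and for finding the sparsest vector in a real subspace [BGLR25]. The approximation algorithm of [BK02] achieves only a nearly linear factor.

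We need a gap of $d^{1-o(1)}$ over the reals, together with a quantitative form of uniqueness. We recall a 2026 announcement by OpenAI of polynomial-factor hardness for the closest vector and nearest codeword problems. We have not checked that work or its sequels. We do not use it, and we make no claim about finite fields or lattices.

### 2.4 The Complexity Assumption

The randomized Exponential Time Hypothesis (rETH) states that, for some $c>0$, no bounded-error algorithm decides 3-SAT on $N$ variables in time $2^{cN}$. By the sparsification lemma [IPZ01], $N$ may count variables and clauses together.

Call a system $\mathbf Ba=g$ *admissible* if:

- it has $N=\ell^8$ unknowns, with $\ell$ an integer, and at most $N$ integer equations;
- every row of $\mathbf B$ has $\ell_1$-norm at most $2N^2$;
- it has exactly one solution $a\in\{0,1\}^N$.

**Lemma 2.1.** *Under rETH, no algorithm running in time $2^{O(N^{7/8})}$ solves every admissible system with probability at least $1/2$.*

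*Proof.* Write a clause with literals $l_1,l_2,l_3$ as $l_1+l_2+l_3+s_1+s_2=3$, using two new Boolean variables. Pad to an eighth power with variables forced to be zero. Draw independent uniform weights $w_i\in\{1,\dots,2N\}$. If there is a solution, the isolation lemma [MVV87] says that the solution of least weight is unique with probability at least $1/2$. For each $t\le2N^2$, append the equation $\langle w,a\rangle=t$, run the algorithm with a time limit, and check its output. A constant number of repetitions decides satisfiability. ∎

## 3 Proposed Construction

Given an admissible system, we want a subspace in which the solution $a$ produces a very sparse vector and nothing else does.

Cut $\{1,\dots,N\}$ into $\ell^2$ intervals of length $\ell^6$. A *window* is a union of two intervals. There are $m\le\ell^4$ windows, each of size $b=2\ell^6$, and every pair of indices lies in some window. Write $v[j]$ for the restriction of a vector $v$ to window $j$.

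We hash each window of an assignment with its own seed and add the results to form a digest. A vector of our subspace lists, for each choice of seeds and each digest, a real solution of the homogenized system. It must also split this real solution into pieces that are proportional to Boolean vectors on any prescribed window. The Boolean solution needs only one piece. A fractional solution needs several pieces for some window, and changing that window's seed sends them to different digests. Thus its support keeps growing until it nearly fills the space of digests.For this to work, the hash must lose almost nothing up to its capacity, and its seed must be much shorter than a window. Put
$$q=2^\ell,\qquad G=\mathbb F_2^{\,\ell^7+\ell+1},\qquad \Sigma=\{0,1\}^b,\qquad \xi=N^{-7}.$$
Given maps $h_\rho:\Sigma\to G$, define the push-forward of a vector-valued function $f$ on $G\times\Sigma$ by
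$$(\pi_\rho f)(z)=\sum_{c\in\Sigma}f\big(z+h_\rho(c),\,c\big),\qquad z\in G.$$
The triangle inequality gives $\|\pi_\rho f\|_{1,2}\le\|f\|_{1,2}$.

**Lemma 3.1.** *There is $L=2^{\ell^7-O(\ell^6\log\ell)}$ for which one can construct, in expected time $2^{O(\ell^6)}$, maps $h_1,\dots,h_q$ with the following property. Every $f:G\times\Sigma\to\mathbb R^N$ that is nonzero at no more than $L$ points satisfies*
$$\max_{1\le\rho\le q}\|\pi_\rho f\|_{1,2}\ge(1-2\xi)\|f\|_{1,2}.$$

Appendix A derives this from the expanders of Guruswami, Umans and Vadhan [GUV09]. We also use the trivial seed $0$, with $h_0=0$.

---

**Algorithm 1: The subspace associated with $\mathbf Ba=g$**

For each window $j$ and each $r\in\{0,\dots,q\}^m$, create a *table* of unknowns $x_{j,r}:G\times\Sigma\to\mathbb R\times\mathbb R^N$. Let $x\in\mathbb R^d$ collect all the unknowns. Output the subspace $V$ defined by the following linear equations.

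- **(V1)** Each value $(\nu_0,\nu)=x_{j,r}(z,c)$ satisfies $\mathbf B\nu=\nu_0g$ and $\nu[j]=\nu_0c$.
- **(V2)** The table $x_{j,r}$ does not depend on $r_j$.
- **(V3)** The function $y_r:=\pi_{r_j}x_{j,r}$ does not depend on $j$.
- **(V4)** For $r=(0,\dots,0)$, the function $y_r$ vanishes outside $z=0$.

---

There are $m(q+1)^m=2^{O(\ell^5)}$ tables, so
$$d=2^{\ell^7+O(\ell^6)}=2^{O(N^{7/8})}. \tag{2}$$
The construction takes expected time $\mathrm{poly}(d)$. By Lemma 2.1, recovering $a$ in time $\mathrm{poly}(d)$ would contradict rETH. We absorb all lower-order factors into
$$M=2^{\lceil\ell^{13/2}\rceil}=d^{o(1)},$$
and note that $d/M\le L$.

## 4 Guarantee for the Construction

The first lemma expresses uniqueness of the Boolean solution geometrically. For a window $j$ and $c\in\Sigma$, define the subspace
$$W_{j,c}=\{\eta\in\mathbb R^N:\ \eta[j]\text{ is a multiple of }c-a[j]\}.$$

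**Lemma 4.1.** *For every unit vector $\eta\in\ker\mathbf B$ there is a window $j$ such that $\operatorname{dist}(\eta,W_{j,c})\ge N^{-3}$ for all $c\in\Sigma$.*

*Proof.* Suppose not. Put $\sigma_p=1-2a_p$. Choose $i$ with $|\eta_i|\ge N^{-1/2}$, and let $\lambda=\sigma_i\eta_i$.

For any $p$, take a window containing both $i$ and $p$. By assumption, there is a scalar $t$ such that each of $\sigma_i\eta_i$ and $\sigma_p\eta_p$ is within $N^{-3}$ of $\{0,t\}$. Since $|\lambda|>N^{-3}$, we have $|t-\lambda|<N^{-3}$. Hence $\sigma_p\eta_p/\lambda$ is within $2N^{-5/2}$ of $\{0,1\}$.

Flip $a_p$ at the indices where this ratio is close to $1$; they include $i$. We obtain a Boolean vector $a'\ne a$ with $\|a'-a-\eta/\lambda\|_\infty\le2N^{-5/2}$. Therefore $\|\mathbf B(a'-a)\|_\infty\le4N^{-1/2}<1$. This vector is integral, so $a'$ is a second solution, a contradiction. ∎

The following theorem is the main technical result.

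**Theorem 4.1.** *For an admissible system, $V$ contains a nonzero vector $x^*\in\{0,1\}^d$ whose support $T$ has size at most $M$ and reveals $a$ in time $\mathrm{poly}(d)$. Moreover, for every $x\in V$ and every set $E$ of at most $d/M$ coordinates,*
$$\min_{\lambda\in\mathbb R}\|x-\lambda x^*\|_1\le M\|x_{E^c}\|_1. \tag{3}$$

**Corollary 4.1.** *Assume rETH and fix $\gamma>0$. No polynomial-time algorithm finds, in a given rational subspace of $\mathbb R^d$, a nonzero vector whose support size is within a factor $d^{1-\gamma}$ of the minimum.*

Indeed, in $V$ such a vector has at most $Md^{1-\gamma}\le d/M$ nonzero coordinates. By (3), it is a multiple of $x^*$.

### 4.1 Proof of Theorem 4.1

The proof examines the seed at which the push-forward has the largest norm. Decoding an assignment from short consistent lists is similar in spirit to [GRS24]. Here the lists carry signed weights and may nearly fill the alphabet.

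**1°. The sparse vector.** Put
$$H(r)=\sum_jh_{r_j}(a[j]),\qquad H_j(r)=\sum_{j'\ne j}h_{r_{j'}}(a[j']).$$
Let $x^*_{j,r}$ equal $(1,a)$ at the cell $(H_j(r),a[j])$ and zero elsewhere. Its push-forward equals $(1,a)$ at $H(r)$ and zero elsewhere. Thus (V1)–(V4) hold. The support has size at most $(N+1)2^{O(\ell^5)}\le M$, and $a$ can be read from any table.

**2°. An upper bound for every table.** Fix $x$ and $E$, and put $t=\sqrt N\|x_{E^c}\|_1$. Apply the linear map
$$(\nu_0,\nu)\mapsto\nu-\nu_0a$$
to all values of $x_{j,r}$ and $y_r$. Call the results $\bar x_{j,r}$ and $\bar y_r$. By (V1),
$$\bar x_{j,r}(z,c)\in W_{j,c}\cap\ker\mathbf B.$$
Let $\Phi=\max_r\|\bar y_r\|_{1,2}$.

In any table, at most $L$ cells contain a coordinate of $E$. Since $\|\nu-\nu_0a\|\le\sqrt N\|(\nu_0,\nu)\|_1$, the other cells contribute at most $t$ to $\|\bar x_{j,r}\|_{1,2}$. By (V2) and (V3), every $\pi_\rho\bar x_{j,r}$ is one of the functions $\bar y_{r'}$. Apply Lemma 3.1 to the cells meeting $E$, and the triangle inequality to the rest. This gives
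$$(1-2\xi)\|\bar x_{j,r}\|_{1,2}\le\Phi+2t\qquad\text{for all }j,r. \tag{4}$$

**3°. A lower bound at the extremal seed.** Choose $r$ attaining $\Phi$. For each $j$ and $z$,
$$\bar y_r(z)=\sum_c\bar x_{j,r}(z+h_{r_j}(c),c).$$
Let $s_j(z)$ be the sum of the norms of these terms. Then $s_j(z)\ge\|\bar y_r(z)\|$.

If $\bar y_r(z)\ne0$, apply Lemma 4.1 to its direction $\eta$. For the resulting window $j$, the projection of $\eta$ onto each $W_{j,c}$ has norm at most $\sqrt{1-N^{-6}}$. Taking the inner product of the last display with $\eta$ gives
$$s_j(z)\ge(1+N^{-6}/2)\|\bar y_r(z)\|.$$
Summing over all $j$ and $z$, we obtain
$$\sum_j\|\bar x_{j,r}\|_{1,2}\ge(m+N^{-6}/2)\Phi.$$
Since $N\ge16m$, some table has norm at least $(1+8\xi)\Phi$.

Now $(1-2\xi)(1+8\xi)\ge1+5\xi$, so (4) yields $\Phi\le2t/(5\xi)$. Substituting this back into (4),
$$\|\bar x_{j,r}\|_{1,2}\le\Delta:=t/\xi\qquad\text{for all }j,r. \tag{5}$$

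**4°. The scalar components.** Let $x^0_{j,r}$ and $y^0_r$ denote the $\nu_0$-components. If $c\ne a[j]$, then (V1) gives $|x^0_{j,r}(z,c)|\le\|\bar x_{j,r}(z,c)\|$. By (5), these cells contribute at most $\Delta$ to $\|x^0_{j,r}\|_1$. Therefore the functions
$$\tilde x_{j,r}(z)=x^0_{j,r}(z+H_j(r),a[j]),\qquad\tilde y_r(z)=y^0_r(z+H(r))$$
satisfy $\|\tilde x_{j,r}-\tilde y_r\|_1\le\Delta$.

The function $\tilde x_{j,r}$ does not depend on $r_j$. Hence changing one entry of $r$ changes $\tilde y_r$ by at most $2\Delta$ in $\ell_1$. By (V4), $\tilde y_{(0,\dots,0)}=\lambda\mathbb 1_{\{0\}}$ for some $\lambda$. Changing the entries one at a time gives
$$\|\tilde x_{j,r}-\lambda\mathbb 1_{\{0\}}\|_1\le(2m+1)\Delta.$$
So the scalar components in each table of $x-\lambda x^*$ have $\ell_1$-norm at most $(2m+2)\Delta$.

Finally, the map in 2° annihilates $x^*$, and
$$\|(\nu_0,\nu)\|_1\le(N+1)|\nu_0|+\sqrt N\|\nu-\nu_0a\|.$$
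Together with (5), this bounds the $\ell_1$-norm of each table of $x-\lambda x^*$ by $(N+1)(2m+3)\Delta$. Summing over the $2^{O(\ell^5)}$ tables proves (3). ∎

## 5 Lower Bounds for Covariance Estimation

Let $\mathcal P(\beta)$ be the class of centered distributions on $\mathbb R^d$ that have invertible covariance and satisfy (SB). An *$\varepsilon$-contaminated sample* from $P$ is an i.i.d. sample from $(1-\varepsilon)P+\varepsilon R$, where $R$ is arbitrary. Throughout this section and the next, fix $\gamma\in(0,1)$, rational without loss of generality, and an integer $k\ge2$.

**Theorem 5.1** (Contamination). *Under rETH, no polynomial-time estimator has the following property for all large $d$. For every $P\in\mathcal P(d^{-1/2-\gamma})$, given a $d^{-1+\gamma}$-contaminated sample of size $d^k$, it achieves distortion $2^{d^k}$ with probability at least $2/3$.*

**Theorem 5.2** (Heavy tails alone). *Under rETH, no polynomial-time estimator has the following property for all large $d$. For every $P\in\mathcal P(d^{-1/2-\gamma})$, given $\delta$ and an i.i.d. sample from $P$ of size*
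$$n\ge d^k+d^{1-\gamma}\log(1/\delta),$$
*it achieves distortion $d^k$ with probability at least $1-\delta$.*

The matching upper bounds use standard arguments, given in Appendix B.

**Proposition 5.1.** *There are absolute constants $c,C>0$ such that the following holds. Consider an $\varepsilon$-contaminated sample of size $n\ge Cd$ from $P\in\mathcal P(\beta)$, with $\beta\le1$ known, and put $\eta=\varepsilon+\log(4/\delta)/n$. Distortion $(2d/\beta)^C$ is achievable with probability $1-\delta$:*

- *(a) in unlimited time, if $\eta\le c$;*
- *(b) in polynomial time, if $\eta\le c/d$;*
- *(c) in polynomial time, if $\eta\le c\beta/\sqrt d$.*

### 5.1 The Hard Distribution

Let $\Pi$ be the orthogonal projector onto $V$. It is rational and computable in time $\mathrm{poly}(d)$. For $\tau\in[0,1]$, let $Q_\tau$ be the law of
$$X=\Pi\sum_{p=1}^{2M^2}\zeta_pe_{I_p}+(\mathbf I-\Pi)\zeta'+\tau\zeta''\mathbf 1. \tag{6}$$
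The indices $I_p$ are uniform on $\{1,\dots,d\}$. The scalars $\zeta_p,\zeta''$ and the entries of $\zeta'\in\mathbb R^d$ are uniform on the midpoints of $2^{d^3}$ equal subintervals of $[-1,1]$. All these variables are independent. The law $Q_\tau$ is symmetric, satisfies $\|X\|\le d$, and can be sampled without knowing $a$.

Call a draw an *inlier* if no $I_p$ belongs to $T$. Let $P_\tau$ be the conditional law of an inlier. The probability of an outlier is
$$\varepsilon_0\le2M^3/d=d^{-1+o(1)}.$$
For an inlier, the first two terms of (6) lie in the hyperplane $\mathcal H=(x^*)^\perp$. Thus $P_\tau$ is the image of $P_1$ under
$$\mathbf A_\tau=\mathbf I-(1-\tau)\frac{\mathbf 1(x^*)^\top}{|T|},$$
which fixes $\mathcal H$ and sends $\mathbf 1$ to $\tau\mathbf 1$.

**Lemma 5.1.** *The covariance $\mathbf S_1$ of $P_1$ satisfies $d^{-4}\mathbf I\preccurlyeq\mathbf S_1\preccurlyeq d^2\mathbf I$. For every $\tau\in(0,1]$, the law $P_\tau$ satisfies* (SB) *with $\beta=(100M^2\sqrt d)^{-1}$ and with $9/10$ in place of $1/2$.*

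*Proof.* **1°.** Let $v\in V\setminus\mathbb Rx^*$. Then $v_{T^c}\ne0$, by (3) with $E=T$. We claim that
$$\#\Big\{i\notin T:\ |v_i|>\frac{\|v_{T^c}\|_1}{2Md}\Big\}\ge\frac d{2M}. \tag{7}$$
Otherwise, the union $E$ of this set and $T$ has size at most $d/M$. The left side of (3) is then at least $\|v_{T^c}\|_1$, while the right side is at most half of that.

**2°.** Fix $u\ne0$ and put $v=\Pi u$. With $\sigma^2=\mathbb E\zeta_1^2\in[1/4,1]$,
$$u^\top\mathbf S_1u=\sigma^2\Big[\frac{2M^2}{d-|T|}\|v_{T^c}\|^2+\|u-v\|^2+\langle\mathbf 1,u\rangle^2\Big]. \tag{8}$$
Write $u=\lambda x^*+u'$ with $u'\perp x^*$. By (3), $\operatorname{dist}(v,\mathbb Rx^*)\le M\sqrt d\,\|v_{T^c}\|$. So the first two terms in the bracket sum to at least $\|u'\|^2/d^2$. Also,
$$\|\lambda x^*\|\le|\lambda||T|\le|\langle\mathbf 1,u\rangle|+\sqrt d\,\|u'\|.$$
It follows that $\|u\|^2\le12d^3\,u^\top\mathbf S_1u$, which gives the lower bound on $\mathbf S_1$. The upper bound follows from $\|X\|\le d$.

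**3°.** Put
$$t=\max\Big\{\frac{\|v_{T^c}\|_1}{2Md},\ \|u-v\|_\infty,\ |\langle\mathbf 1,u\rangle|\Big\}.$$
By (8), $u^\top\mathbf S_1u\le25M^4dt^2$. Given the indices, $\langle X,u\rangle$ is a linear combination of independent grid variables. By (7), some coefficient has absolute value at least $t$, except with probability $e^{-M}$. Conditioning on all the other variables gives
$$P_1\{|\langle X,u\rangle|<t/20\}\le1/20+2^{-d^3}+e^{-M}\le1/10.$$
This proves the claim for $P_1$. Affine invariance extends it to $P_\tau$. ∎

**Lemma 5.2.** *Let $K\ge1$ and $\tau=1/(2Kd)$. If*
$$K^{-1}\mathbf A_\tau\mathbf A_\tau^\top\preccurlyeq\widehat{\mathbf S}\preccurlyeq K\mathbf A_\tau\mathbf A_\tau^\top,$$
*then $T=\{i:(\widehat{\mathbf S}^{-1})_{ii}>K\}$.*

*Proof.* The entry $(\widehat{\mathbf S}^{-1})_{ii}$ is within a factor $K$ of $\|\mathbf A_\tau^{-1}e_i\|^2$. For $i\notin T$, we have $\mathbf A_\tau^{-1}e_i=e_i$. For $i\in T$, the $i$-th coordinate of $\mathbf A_\tau^{-1}e_i$ is $1+(1/\tau-1)/|T|\ge2K$. ∎

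### 5.2 Proof of Theorems 5.1 and 5.2

**1°. Contamination.** Take $K=d^42^{d^k}$ and $\tau=1/(2Kd)$. The number $\tau$ has $\mathrm{poly}(d)$ bits. By Lemma 5.1, $P_\tau\in\mathcal P(d^{-1/2-\gamma})$, and its covariance is within a factor $d^4$ of $\mathbf A_\tau\mathbf A_\tau^\top$. Since $\varepsilon_0\le d^{-1+\gamma}$, a sample from $Q_\tau$ is a valid contaminated sample.

Run the supposed estimator on such a sample. With probability at least $2/3$, Lemma 5.2 recovers $T$, and hence $a$. By (2), this contradicts Lemma 2.1.

**2°. Heavy tails.** We turn the outliers into a very rare part of the distribution itself. Take
$$K=2d^{k+4},\qquad\tau=\frac1{2Kd},\qquad\omega=\tau^2d^{-8},\qquad P'=(1-\omega)P_\tau+\omega Q_\tau.$$
Under $Q_\tau$ we have $\|\mathbf A_\tau^{-1}X\|\le d^2/\tau$. In these coordinates, the component $\omega Q_\tau$ therefore contributes at most $d^{-4}\mathbf I\preccurlyeq\mathbf S_1$ to the covariance. So the covariances of $P'$ and $P_\tau$ are within a factor $2$ of each other. Lemma 5.1 now gives $P'\in\mathcal P(d^{-1/2-\gamma})$.

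Run the supposed estimator on a sample from $Q_\tau$, with
$$n=2d^k,\qquad\delta=2^{-\lfloor d^{k-1+\gamma}\rfloor}.$$
These values satisfy the sample-size condition. Let $F$ be the event that the output fails to have distortion $d^k$ relative to the covariance of $P'$. When the sample comes from $P'$, this event has probability at most $\delta$.

The laws $Q_\tau$ and $P'$ are mixtures of the same two components, with outlier weights $\varepsilon_0$ and $\omega\varepsilon_0$. A given pattern of $o$ outliers is thus at most $\omega^{-o}$ times more likely under $Q_\tau$. By Markov's inequality,
$$Q_\tau^{\otimes n}(F)\le\tfrac1{10}+\omega^{-10\varepsilon_0n}\delta\le\tfrac1{10}+\exp\big(d^{k-1+o(1)}\big)\delta=\tfrac1{10}+o(1).$$
Outside $F$, Lemma 5.2 recovers $a$, again contradicting Lemma 2.1. ∎

## 6 Applications

The classical theory assumes only that the clean data are in *general position*. For scatter, we take this to mean that any $d$ points are linearly independent and any $d+1$ are affinely independent. For regression in dimension $p$, it means that any $p$ covariate vectors are linearly independent. The next lemma, proved in Appendix C, shows that our inliers qualify.

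**Lemma 6.1.** *Let $n=d^k$. With probability $1-o(1)$, any $d-1$ among $n$ independent draws from $P_0$ are linearly independent. With probability $1-o(1)$, $n$ independent draws from $P_1$ are in general position.*

### 6.1 Breakdown Point of Scatter Estimators

Write $|\mathbf X|$ for the bit length of a rational data set $\mathbf X$ with $n$ points. An estimator *withstands* a fraction $\varepsilon$ of outliers if there is a polynomial $\mathsf p$ with the following property. Let $\mathbf X$ be in general position, let $\mathbf X'$ differ from it in at most $\varepsilon n$ points, and let $\mathbf A$ be an invertible rational matrix. Then, with probability at least $2/3$,
$$2^{-\mathsf p(|\mathbf X|)}\mathbf A\mathbf A^\top\preccurlyeq\widehat{\mathbf S}(\mathbf A\mathbf X')\preccurlyeq2^{\mathsf p(|\mathbf X|)}\mathbf A\mathbf A^\top. \tag{9}$$

For an equivariant estimator, $\mathbf A$ cancels. Then (9) is the usual requirement that outliers cannot drive an eigenvalue to zero or infinity, with an exponential bound on the bias. Some quantitative bound is needed in the bit model, because exhaustive search counts as polynomial time on inputs with exponentially many bits.

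The centered MCD, taken over subsets of size $\lceil(n+d)/2\rceil$, satisfies (9) with up to $(n-d)/2$ outliers. Every such subset contains $d$ clean points, which bounds the smallest eigenvalue from below. Comparison with an entirely clean subset bounds the determinant from above. At the other extreme, the second-moment matrix of $d$ distinct randomly chosen points withstands a fraction $1/(3d)$. Polynomial time allows almost no improvement on this last rule.

**Theorem 6.1.** *Under rETH, no polynomial-time estimator withstands a fraction $d^{-1+\gamma}$ of outliers for all large $d$ and all $n\ge d^k$.*

*Proof.* Draw $n=d^k$ points from $Q_\tau$, and write them as $\mathbf A_\tau\mathbf X'$. For the analysis, form $\mathbf X$ by replacing the outliers in $\mathbf X'$ with fresh draws from $P_1$. Then $\mathbf X$ is an i.i.d. sample from $P_1$. By Lemma 6.1 and Markov's inequality, with probability $1-o(1)$ it is in general position and differs from $\mathbf X'$ in at most $d^{-1+\gamma}n$ points.

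The length $|\mathbf X|$ is bounded by a known polynomial in $d$ that does not depend on $\tau$. We can therefore fix $K=2^{\mathrm{poly}(d)}\ge2^{\mathsf p(|\mathbf X|)}$ first, and then take $\tau=1/(2Kd)$. Now (9) and Lemma 5.2 recover $a$, contradicting Lemma 2.1. ∎

### 6.2 Breakdown Point of Regression Estimators

A deterministic estimator $\widehat w$, computed from pairs $(Z_i,Y_i)\in\mathbb R^p\times\mathbb R$, is *regression and scale equivariant* if
$$\widehat w\big((Z_i,\lambda Y_i+\langle v,Z_i\rangle)_i\big)=\lambda\,\widehat w\big((Z_i,Y_i)_i\big)+v\qquad(\lambda\ne0,\ v\in\mathbb R^p).$$
Its breakdown point at a data set is the smallest fraction of pairs whose replacement can make $\widehat w$ unbounded. Here no quantitative bound on the bias is needed.

**Theorem 6.2.** *Assume rETH. Let $\widehat w$ be regression and scale equivariant, and computable in polynomial time to accuracy $1/3$ in each coordinate. Then, for infinitely many $p$, its breakdown point is at most $p^{-1+\gamma}$ at some data set in general position with $n\ge p^k$ points.*

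*Proof.* Suppose not. Put $p=d-1$, and draw $n=d^k$ points $X_i$ from $Q_0$. By trying all coordinates, we may assume that we know some $j\in T$. Let $Y_i$ be minus the $j$-th coordinate of $X_i$. Let $Z_i$ and $w^*$ be $X_i$ and $x^*$ with that coordinate deleted. Every inlier satisfies $Y_i=\langle w^*,Z_i\rangle$.

For the analysis, replace the outliers with fresh draws from $P_0$. Deleting coordinate $j$ is an isomorphism from $\mathcal H$ to $\mathbb R^p$. By Lemma 6.1 and Markov's inequality, with probability $1-o(1)$ this clean data set is in general position and differs from ours in at most $p^{-1+\gamma}n$ pairs.

We finish with the classical exact-fit argument [RL87]. Replace each observed $Y_i$ by
$$\langle w^*,Z_i\rangle+\lambda\big(Y_i-\langle w^*,Z_i\rangle\big).$$
This changes only the outliers, and it changes the estimate to $w^*+\lambda(\widehat w-w^*)$. The estimate must stay bounded as $\lambda\to\infty$, so $\widehat w=w^*$. Rounding recovers $x^*$, contradicting Lemma 2.1. ∎

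The order $1/p$ is attainable for $n\ge p^2$ and $p\ge4$. Split the data into blocks of $p$ points, interpolate each nonsingular block, and keep the fit with the smallest median absolute residual. With fewer than $\lfloor n/p\rfloor$ outliers, one block is clean. The selected fit then has bounded residuals at $p$ or more clean points, so it is bounded.

## 7 Conclusion

Under rETH, the $1/d$ breakdown point of classical M-estimators is optimal, up to a factor $d^{o(1)}$, among polynomial-time affine-invariant estimators with at most exponential bias. Under a weak small-ball condition, the same obstruction forces the dimension to multiply $\log(1/\delta)$ in the sample size. Efficient estimators that do better must give up affine invariance or use stronger properties of the clean distribution.

Several questions remain. Our reduction takes subexponential time, and we do not know whether $\mathrm{NP}\not\subseteq\mathrm{BPP}$ would suffice. We have not treated estimators of location alone. Finally, we do not know whether the contamination level $\beta/\sqrt d$ in Proposition 5.1(c) is optimal for $\beta\gg d^{-1/2}$.

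## Appendix A. Proof of Lemma 3.1

We use the following result [GUV09, Theorem 3.3]. Let $\mathsf E\in\mathbb F_q[Y]$ be irreducible of degree $N$, and let $p,t$ be positive integers. For a polynomial $F$ of degree less than $N$ and $\rho\in\mathbb F_q$, put
$$\Gamma_\rho(F)=\big((F^{p^i}\bmod\mathsf E)(\rho)\big)_{0\le i<t}.$$
Then every set $\mathcal A$ of at most $p^t$ such polynomials satisfies
$$\sum_{\rho\in\mathbb F_q}|\Gamma_\rho(\mathcal A)|\ge\big(q-(N-1)(p-1)t\big)|\mathcal A|.$$

**1°.** Take $t=\ell^6$, and let $p$ be the largest power of two not exceeding $q/N^9$. Then $L:=p^t=2^{\ell^7-O(\ell^6\log\ell)}$ and $Npt/q\le\xi$. Since $p$ is a power of the characteristic, each $\Gamma_\rho$ is $\mathbb F_2$-linear, as observed by Cheraghchi [Che10].

**2°.** Restrict these maps to an $\mathbb F_2$-subspace $U$ of dimension $\dim G+b$. Their target has dimension $\ell^7$ over $\mathbb F_2$, so each kernel has dimension at least $b+\ell+1$. A uniformly random linear map $\phi:U\to\mathbb F_2^b$ fails to be surjective on a given kernel with probability at most $2^{-\ell-1}$. With probability at least $1/2$, it is therefore surjective on all $q$ kernels. We check this and resample if necessary.

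Identify $U$ with $G\times\mathbb F_2^b$ so that $\phi(z,c)=c$. For each $\rho$ and $c$, choose $h_\rho(c)$ with $(h_\rho(c),c)\in\ker\Gamma_\rho$. Then $\Gamma_\rho(z,c)=\Gamma_\rho(z+h_\rho(c),0)$. Consequently, for uniform $\rho$ and $|\mathcal A|\le L$,
$$\mathbb E_\rho\big|\{z+h_\rho(c):(z,c)\in\mathcal A\}\big|\ge(1-\xi)|\mathcal A|. \tag{10}$$
Label these $q$ seeds by $1,\dots,q$.

**3°.** We pass from sets to norms as in [BGI+08]. List the nonzero values $f_1,f_2,\dots$ of $f$ by decreasing norm. Call a cell *late* if its image $z+h_\rho(c)$ coincides with that of an earlier cell. The triangle inequality in each fiber gives
$$\|\pi_\rho f\|_{1,2}\ge\|f\|_{1,2}-2\sum_{i\text{ late}}\|f_i\|.$$
By (10), the expected number of late cells among the first $i$ is at most $\xi i$. Summation by parts gives $\mathbb E_\rho\sum_{i\text{ late}}\|f_i\|\le\xi\|f\|_{1,2}$. ∎

## Appendix B. Proof of Proposition 5.1

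All three estimators are equivariant, so assume $\mathbf S=\mathbf I$. Call an observation a *core point* if it is uncontaminated and has norm at most $5\sqrt d$. For $\varepsilon\le0.01$, this has probability at least $0.95$.

Complements of slabs form a class of VC dimension $O(d)$. By (SB) and the Vapnik–Chervonenkis inequality, the following holds with probability at least $1-\delta/2$:

> $(\ast)$ There are at least $0.9n$ core points. For every unit vector $u$, at least $n/4$ of them satisfy $|\langle X_i,u\rangle|\ge\beta$.

Write $\mathbf S_I=n^{-1}\sum_{i\in I}X_iX_i^\top$ and $K_0=200d/\beta^2$.

**(a)** Under $(\ast)$, every set $I$ of size at least $0.9n$ has $\mathbf S_I\succcurlyeq0.15\beta^2\mathbf I$, and the set of core points has $\mathbf S_I\preccurlyeq25d\,\mathbf I$. Among sets of size at least $0.9n$, choose $I$ such that $\mathbf S_I\preccurlyeq K_0\mathbf S_J$ for every other such set $J$. The core is a valid choice. Any valid choice satisfies $0.15\beta^2\mathbf I\preccurlyeq\mathbf S_I\preccurlyeq25dK_0\mathbf I$.

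**(b)** We use the median trick [NY83]. Split the sample into blocks of size $C_1d$, with $C_1$ a large constant. If $c$ is small enough, each block has probability at least $0.9$ of being uncontaminated, satisfying $(\ast)$ at its own size, and having a sample covariance of trace at most $50d$. The covariances of any two such good blocks are within a factor $K_0$.

There are at least $\log(4/\delta)/(2C_1c)$ blocks. By Hoeffding's inequality, most are good with probability $1-\delta$. Output a block covariance that is within a factor $K_0$ of more than half of the block covariances. It is then within $K_0$ of a good one.

**(c)** We combine outlier removal [DV04] with the $\ell_1$ relaxation of [SWW12]. Put $\lambda=\lceil20\sqrt d/\beta\rceil$. Start with $I=\{1,\dots,n\}$, and define $\varphi_I(u)=n^{-1}\sum_{j\in I}|\langle X_j,u\rangle|$. While some $i\in I$ and some $u$ satisfy $|\langle X_i,u\rangle|>\lambda\varphi_I(u)$, delete $i$. Each test is a linear program.

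As long as $I$ contains the core, $(\ast)$ gives $\varphi_I(u)\ge\beta\|u\|/4$. So no core point is ever deleted.

Put $\eta_0=1/(10\lambda)$, which is at least $\eta$ for small $c$. An observation is contaminated, or has norm above $\sqrt{d/\eta_0}$, with probability at most $2\eta_0$. By Chernoff's bound, there are at most $5\eta_0n$ such observations, except with probability $e^{-\eta_0n}\le\delta/4$. At termination, every unit vector $u$ therefore satisfies
$$\varphi_I(u)\le\sqrt{d/\eta_0}+5\eta_0\lambda\,\varphi_I(u),$$
so $\varphi_I(u)\le2\sqrt{d/\eta_0}$. All remaining points have norm at most $2\lambda\sqrt{d/\eta_0}$. Hence $(\beta^2/4)\mathbf I\preccurlyeq\mathbf S_I\preccurlyeq40\lambda^3d\,\mathbf I$. ∎

## Appendix C. Proof of Lemma 6.1

Let $Z_i\sim P_0$ be independent, and put $X_i=Z_i+\zeta_i''\mathbf 1\sim P_1$. Let $U_i\subseteq\mathcal H$ be the span of $V^\perp$ and the $2M^2$ vectors $\Pi e_{I_p}$ used in draw $i$. As the coefficients in (6) range over the reals, $Z_i$ ranges over $U_i$.

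**1°.** Fix $j\le d-1$ draws. Starting from $V^\perp$, add their vectors $\Pi e_{I_p}$ in $2j$ batches of size $M^2$. If the current span is not $\mathcal H$, it is orthogonal to some $v\in V\setminus\mathbb Rx^*$. Since $\langle v,\Pi e_I\rangle=v_I$, (7) shows that the next batch fails to enlarge the span with probability at most $e^{-M/2}$.

If the final dimension is less than $j$, at least $j$ batches failed in this way. This has probability at most $4^je^{-jM/2}$. Moreover,
$$\sum_{j\ge1}\big(4ne^{-M/2}\big)^j=o(1).$$
So, with probability $1-o(1)$, every family of $j\le d-1$ of the spaces $U_i$ spans dimension at least $j$.

**2°.** Condition on indices with this property. Rado's theorem [Rad42] says that a finite family of subspaces has linearly independent representatives if every $j$ of its members span dimension at least $j$. Hence, for any $d-1$ of the $Z_i$, some maximal minor is a nonzero polynomial in the coefficients.

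The determinant of any $d$ of the $X_i$ is also a nonzero polynomial: specialize $d-1$ of them to a basis of $\mathcal H$ and the last to $\mathbf 1$. The same holds for the affine determinant of any $d+1$ points, by specializing the additional point to $0$.

There are at most $3n^{d+1}$ such polynomials, each of degree at most $d$. By the Schwartz–Zippel lemma, the probability that any of them vanishes is at most $3n^{d+1}d\,2^{-d^3}=o(1)$. ∎

## References

- [ABSS97] S. Arora, L. Babai, J. Stern, Z. Sweedyk. The hardness of approximate optima in lattices, codes, and systems of linear equations. *J. Comput. Syst. Sci.*, 1997.
- [AZ26] P. Abdalla, N. Zhivotovskiy. Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails. *J. Eur. Math. Soc.*, 2026.
- [Ber06] T. Bernholt. Robust estimators are hard to compute. Technical report, Universität Dortmund, 2006.
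- [BGI+08] R. Berinde, A. Gilbert, P. Indyk, H. Karloff, M. Strauss. Combining geometry and combinatorics: a unified approach to sparse signal recovery. *Allerton*, 2008.
- [BGLR25] V. Bhattiprolu, V. Guruswami, E. Lee, X. Ren. Inapproximability of finding sparse vectors in codes, subspaces, and lattices. *FOCS*, 2025.
- [BK02] P. Berman, M. Karpinski. Approximating minimum unsatisfiability of linear equations. *SODA*, 2002.
- [Che10] M. Cheraghchi. *Applications of Derandomization Theory in Coding*. PhD thesis, EPFL, 2010.
- [CHK+20] Y. Cherapanamjeri, S. Hopkins, T. Kathuria, P. Raghavendra, N. Tripuraneni. Algorithms for heavy-tailed statistics: regression, covariance estimation, and beyond. *STOC*, 2020.
- [DKS17] I. Diakonikolas, D. Kane, A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. *FOCS*, 2017.
- [DV04] J. Dunagan, S. Vempala. Optimal outlier removal in high-dimensional spaces. *J. Comput. Syst. Sci.*, 2004.
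- [GR09] V. Guruswami, P. Raghavendra. Hardness of solving sparse overdetermined linear systems: a 3-query PCP over integers. *ACM Trans. Comput. Theory*, 2009.
- [GRS24] V. Guruswami, X. Ren, S. Sandeep. Baby PIH: parameterized inapproximability of Min CSP. *CCC*, 2024.
- [GUV09] V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *J. ACM*, 2009.
- [HL19] S. Hopkins, J. Li. How hard is robust mean estimation? *COLT*, 2019.
- [HM13] M. Hardt, A. Moitra. Algorithms and hardness for robust subspace recovery. *COLT*, 2013.
- [HO02] D. Hawkins, D. Olive. Inconsistency of resampling algorithms for high-breakdown regression estimators and a new algorithm. *J. Amer. Statist. Assoc.*, 2002.
- [HT26] S. Hopkins, S. Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303, 2026.
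- [IPZ01] R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *J. Comput. Syst. Sci.*, 2001.
- [Mar76] R. Maronna. Robust M-estimators of multivariate location and scatter. *Ann. Statist.*, 1976.
- [MaZ02] R. Maronna, R. Zamar. Robust estimates of location and dispersion for high-dimensional datasets. *Technometrics*, 2002.
- [Men15] S. Mendelson. Learning without concentration. *J. ACM*, 2015.
- [MVV87] K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. *Combinatorica*, 1987.
- [MZ20] S. Mendelson, N. Zhivotovskiy. Robust covariance estimation under $L_4$–$L_2$ norm equivalence. *Ann. Statist.*, 2020.
- [NY83] A. Nemirovsky, D. Yudin. *Problem Complexity and Method Efficiency in Optimization*. Wiley, 1983.
- [OlR24] R. Oliveira, Z. Rico. Improved covariance estimation: optimal robustness and sub-Gaussian guarantees under heavy tails. *Ann. Statist.*, 2024.
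- [OR19] D. Ostrovskii, A. Rudi. Affine invariant covariance estimation for heavy-tailed distributions. *COLT*, 2019.
- [Rad42] R. Rado. A theorem on independence relations. *Quart. J. Math.*, 1942.
- [RL87] P. Rousseeuw, A. Leroy. *Robust Regression and Outlier Detection*. Wiley, 1987.
- [RV99] P. Rousseeuw, K. Van Driessen. A fast algorithm for the minimum covariance determinant estimator. *Technometrics*, 1999.
- [SWW12] D. Spielman, H. Wang, J. Wright. Exact recovery of sparsely-used dictionaries. *COLT*, 2012.
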